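# Caffarelli's $C^{1,\alpha}$ estimate for $k$-Hessian equations with bounded measurable density

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $2\le k\le n$, strictly $k$-convex solutions of $\lambda\le\sigma_k(D^2u)\le\Lambda$ are $C^{1,\alpha}$ for every $\alpha<\sqrt{\lambda/\Lambda}$. No convexity of the solution and no continuity of the density are assumed. As a consequence, we obtain interior and global second derivative estimates for $\sigma_k(D^2u)=\psi(x,u,Du)$ for every $k$, with $\psi$ merely Hölder continuous.

## 1. Introduction

Let $2\le k\le n$. Let $\Gamma_k$ be the cone of symmetric matrices with $\sigma_1,\dots,\sigma_k>0$, and for $t>0$ put
$$K_t=\{X\in\Gamma_k:\sigma_k(X)\ge t\}.$$
We use the following viscosity notions for a continuous function $u$.

- $u$ is *$k$-convex* if every $C^2$ function touching it from above has Hessian in $\overline{\Gamma_k}$ at the contact point.
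- $\sigma_k(D^2u)\ge f$ if every $C^2$ function touching $u$ from above at $x$ has Hessian in $K_{f(x)}$.
- $\sigma_k(D^2u)\le g$ if no $C^2$ function touching $u$ from below at $x$ has Hessian in the interior of $K_{g(x)}$.

We study
$$0<\lambda\le\sigma_k(D^2u)\le\Lambda. \tag{1}$$
By the comparison principle [TW], (1) holds for every continuous $k$-convex function whose Hessian measure has a density between $\lambda$ and $\Lambda$.

### Previous results

For $k=n$, Caffarelli [C] proved that strictly convex solutions of (1) are $C^{1,\alpha}$. His proof uses affine invariance and convex sections, neither of which is available for $k<n$.

For $k=2$, interior $C^{1,\alpha}$ estimates were recently proved by He [He] and Lyu [L1], with no strictness assumption. For general $k$, Wu obtained global $C^{1,\alpha}$ estimates for *convex* solutions (see the account in [L1]). For *continuous* and *Hölder* densities there is now a $W^{2,p}$ and $C^{2,\alpha}$ theory [L2, L3]; see also [JLZ, HLT].

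To my knowledge, for $3\le k\le n-1$ and arbitrary $\Lambda/\lambda$, the analogue of Caffarelli's theorem was open, even with $C^1$ in place of $C^{1,\alpha}$.

### New results

We express strict $k$-convexity through a barrier $w$, as in Chou–Wang [CW].

**Theorem 1.** *Let $\Omega\subset\mathbb R^n$ be bounded and open, and let $u\in C(\overline\Omega)$ satisfy (1). Let $w\in C(\overline\Omega)$ be $k$-convex, with $w\le u$ on $\partial\Omega$. Then*
$$u\in C^{1,\alpha}_{\rm loc}(\{w>u\})\qquad\text{for every }0<\alpha<\sqrt{\lambda/\Lambda}.$$
*For $t>0$, the $C^{1,\alpha}$ norm on $\{w-u\ge4t\}$ is bounded in terms of $n,k,\lambda,\Lambda,\alpha,t$, $\sup(|u|+|w|)$, $\operatorname{dist}(\{w-u\ge t\},\partial\Omega)$ and the modulus of continuity of $w$.*

In particular, $u\in C^{1,\alpha}_{\rm loc}(\Omega)$ in each of the following cases.

- $u=0$ on $\partial\Omega$. Take $w=0$.
- $\Omega$ is smooth and uniformly $(k-1)$-convex, and $u|_{\partial\Omega}$ is smooth. Take for $w$ the smooth admissible solution of $\sigma_k(D^2w)=\lambda/2$ with the same boundary values [CNS].

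In both cases (1) prevents $u-w$ from having an interior maximum, so $u<w$ in $\Omega$.

For $k\ge3$ the barrier cannot be dropped. The Pogorelov-type function $|x'|+|x'|^{k/2}(1+x_k^2)$, with $x'\in\mathbb R^{k-1}$, satisfies (1) near $0$ and is not $C^1$. The exponent must depend on $\Lambda/\lambda$, already for $k=n=2$ [W]. Our exponent is independent of $n$ and $k$; I do not claim it is optimal.

Guan, Li and Li [GLL] asked for second derivative estimates for admissible solutions of
$$\sigma_k(D^2u)=\psi(x,u,Du)>0. \tag{2}$$
For $\psi\in C^2$, the global estimate is known for $k=n$, for $k=2$ [GRW], and for $k=n-1,n-2$ [RW1, RW2]. Most recently Yan [Y] proved it for $k\ge n/2$; see also [Ya]. To my knowledge, the range $3\le k<n/2$ was open without additional convexity assumptions.

**Theorem 2.** *Let $2\le k\le n$, and let $\psi>0$ be locally Hölder continuous on $\overline\Omega\times\mathbb R\times\mathbb R^n$.*

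*(a) If $u$ is a Lipschitz viscosity solution of (2) and $w$ is as in Theorem 1, then $u\in C^{1,1}_{\rm loc}(\{w>u\})$.*

*(b) If $\Omega$ is a bounded $C^3$ domain and $u\in C^2(\overline\Omega)$ is a $k$-convex solution of (2), then $\sup_\Omega|D^2u|\le C$. Here $C$ depends only on $n,k,\Omega,\psi$, $\|u\|_{C^1}$ and $\sup_{\partial\Omega}|D^2u|$.*

The corresponding problem for curvature equations is not treated here.

### Method

Ren and Wang [RW2] exploit a surplus in the concavity of $\sigma_k$ in one distinguished direction. They split off that direction, express the remaining terms through the Newton defects $\sigma_{k-1}^2-\sigma_k\sigma_{k-2}$, and complete squares. They then argue separately according to the size of $\kappa_i\sigma_k^{ii}/\sigma_k$.

Their argument differentiates the equation twice, which is impossible for (1). Ours has some similar features but works at a finite scale, taking the direction $e$ of a chord as the distinguished direction. The Newton defect shows that shearing a Hessian along $e$ costs essentially only a multiple of $e\otimes e$. A dichotomy on $\sigma_k^{ee}$ shows that stretching along $e$ by a factor $S$ multiplies $\sigma_k$ by $S^2$.

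These facts are combined with a maximum principle for Korevaar's concavity function [K], in the spirit of Ishii–Lions [IL]. Hung, Liu and Trudinger [HLT] recently used a three-point principle with a moving middle point for Dini densities when $k=2$ or $k=n$. The localizing weight is that of Pogorelov and Chou–Wang.

## 2. Shearing and stretching

We write $|X|$ for the operator norm and $X[\xi]=\xi\cdot X\xi$. For a unit vector $e$, we write $\xi_e=\xi\cdot e$, and $X|e$ is the restriction of the form $X$ to $e^\perp$. Our convention is $(e\otimes v)\xi=(v\cdot\xi)e$.

The following facts are standard (see [CNS, LT]).

- $\Gamma_k$ is a convex component of $\{\sigma_k>0\}$, and $\sigma_k^{1/k}$ is concave on it. The set $K_t$ is closed and convex, and $K_t+\overline{\Gamma_k}\subset K_t$.
- For $X\in\Gamma_k$, the matrix $F=D\sigma_k(X)$ is positive definite. Moreover $F[e]=\sigma_{k-1}(X|e)$, $X|e\in\Gamma_{k-1}$, and $|X|\le\operatorname{tr}X$.
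- For $Y\in\Gamma_{k-1}$, Maclaurin's inequality gives $\sigma_k(Y)\le C\sigma_{k-1}(Y)^{k/(k-1)}$.

Conversely,
$$X|e\in\Gamma_{k-1}\ \text{ and }\ \sigma_k(X)>0\quad\Longrightarrow\quad X\in\Gamma_k. \tag{3}$$
Indeed, $\sigma_j(X+te\otimes e)=\sigma_j(X)+t\sigma_{j-1}(X|e)$. So the ray $t\ge0$ stays in $\{\sigma_k>0\}$ and eventually lies in $\Gamma_k$.

**Lemma 3.** *For $X\in\Gamma_k$ and $|e|=1$, we have $|FXe|\le C_k|X|\,F[e]$, where $C_k=1+2\sqrt k$.*

*Proof.* Diagonalize $X$, with eigenvalues $\kappa_1\ge\dots\ge\kappa_n$. Then $F$ is diagonal, with entries $F_j\ge F_1>0$. Fix $j\ne1$, and let $s_l$ be $\sigma_l$ of the eigenvalues other than $\kappa_1,\kappa_j$. Expanding in $\kappa_1,\kappa_j$ gives
$$F_1F_j-\sigma_k(X)s_{k-2}=s_{k-1}^2-s_ks_{k-2},\qquad \kappa_1F_1-\kappa_jF_j=(\kappa_1-\kappa_j)s_{k-1}.$$
The first identity is the one behind the form $\mathbf A_{k;i}$ of [RW2]; compare also [LT].

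By Newton's inequality its right side is at least $s_{k-1}^2/k$. Since $s_{k-2}>0$, we get $s_{k-1}^2\le kF_1F_j$. The second identity then gives $|\kappa_jF_j|\le C_k|X|\sqrt{F_1F_j}$, which also holds for $j=1$. Hence
$$|FXe|^2\le C_k^2|X|^2F_1\,F[e]\le C_k^2|X|^2F[e]^2.\qquad\square$$

**Lemma 4 (shearing).** *There are $c,C>0$, depending only on $k$, with the following property. If $X\in K_t$, $|e|=1$, $|v|\le c$ and $T=I+e\otimes v$, then*
$$T^{\mathsf T}XT+C|X||v|\,(e\otimes e+v\otimes v)\in K_t.$$

*Proof.* For $0\le s\le1$ put
$$T_s=I+se\otimes v,\qquad v_s=\frac{v}{1+sv\cdot e},\qquad e_s=(T_s^{-1})^{\mathsf T}e.$$
With $b=8C_k|X||v|$, define
$$X_s=T_s^{\mathsf T}\Big(X+b\int_0^se_\tau\otimes e_\tau\,d\tau\Big)T_s.$$
For small $c$ we have $|v_s|\le2|v|$ and $|X_s|\le2|X|$. Since $\dot T_s=T_s(e\otimes v_s)$,
$$\dot X_s=(v_s\otimes e)X_s+X_s(e\otimes v_s)+b\,e\otimes e.$$
As long as $X_s\in\Gamma_k$, Lemma 3 with $F=D\sigma_k(X_s)$ gives
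$$\frac d{ds}\sigma_k(X_s)=2v_s\cdot FX_se+bF[e]\ge0.$$
So $X_s$ never leaves $K_t$. Finally $T^{\mathsf T}e_\tau=e+(1-\tau)v_\tau$, and therefore
$$X_1\le T^{\mathsf T}XT+b(2e\otimes e+8v\otimes v).\qquad\square$$

**Stretching.** Let $R_S=I-(1+S)e\otimes e$, which multiplies $e$ by $-S$. In an orthonormal basis containing $e$, passing from $X$ to $R_SXR_S$ multiplies the principal minors involving $e$ by $S^2$ and fixes the others. Therefore
$$\sigma_k(R_SXR_S+b\,e\otimes e)=S^2\sigma_k(X)+b\,\sigma_{k-1}(X|e)-(S^2-1)\sigma_k(X|e). \tag{4}$$
If $X\in\Gamma_k$ and this number is positive, then $R_SXR_S+b\,e\otimes e\in\Gamma_k$ by (3).

## 3. A Lipschitz bound

We include a short proof of the gradient bound we need. For gradient estimates with rough data, see also [He].

**Lemma 5.** *If $u\in C(\overline B_{2R})$ satisfies (1), then $|Du|\le C(n)(R^{-1}\operatorname{osc}u+\Lambda^{1/k}R)$ a.e. in $B_R$, and $u$ is Lipschitz there.*

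*Proof.* Scale to $R=1$, put $a=\operatorname{osc}u$, and fix $x_0\in B_1$. On $(0,4]$, the function $\omega(r)=r-r^{3/2}/4$ satisfies $\omega\ge r/2$ and $\omega''\le-3/32$. It suffices to show that, for $L=C(n)(a+\Lambda^{1/k})$,
$$u(y)-u(x)-L\omega(|y-x|)-4a|x-x_0|^2\le0\quad\text{on }\overline B_2\times\overline B_2.$$

Suppose the maximum is positive. For $L\ge4a$ it is attained at an interior point with $x\ne y$. Put $e=(y-x)/|y-x|$ and $N=3L/32$.

Apply the theorem on sums [CIL, Theorem 3.2], and test its matrix inequality on pairs of vectors whose difference is parallel to $e$. For small $\delta>0$ we obtain $B\in K_\lambda$ and $A\notin\operatorname{int}K_\Lambda$ with
$$B[e]\le-N/2,\qquad A\ge\operatorname{diag}(N,B|e)-(8a+\delta)I.$$

For $0\le t\le N/(2n)$ let $Y_t=\operatorname{diag}(nt-N/2,\ B|e-tI)$. The matrix $Y_0$ dominates $(B+R_1BR_1)/2$, so it lies in $K_\lambda$. While $Y_t\in\Gamma_k$, the inequality $Y_t[e]\le0$ gives
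$$F[e]\ge\sigma_{k-1}(Y_t)=\frac{\operatorname{tr}F}{n-k+1}.$$
Hence $\frac d{dt}\sigma_k(Y_t)=(n+1)F[e]-\operatorname{tr}F\ge0$, and $Y_t$ stays in $K_\lambda$. Now
$$A\ge Y_{N/(2n)}+\Big(\frac N{2n}-8a-\delta\Big)I.$$
For large $C(n)$ this puts $A$ in the interior of $K_\Lambda$, a contradiction. $\square$

## 4. The three-point estimate

Let $U$ be bounded and open, let $0<r_0\le1$, and let $U'$ be the $2r_0$-neighbourhood of $U$. Let $u$ be locally Lipschitz on $U'$ with $|Du|\le L$. The weight $\varphi$ is one of the following:

- $\varphi\equiv1$;
- $\varphi=w-u$, where $w$ is smooth and $k$-convex on $U'$, $|Dw|\le L$, $\varphi>0$ in $U$, and $\varphi=0$ on $\partial U$.

A *triple* is $(x,h,\theta)$ with $x\in U$, $0<|h|\le r_0$ and $0\le\theta\le1$. We write
$$r=|h|,\quad e=h/r,\quad m=\theta(1-\theta),\quad y=x+(1-\theta)h,\quad z=x-\theta h,$$
$$\mathcal C(x,h,\theta)=\theta u(y)+(1-\theta)u(z)-u(x).$$
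Note that $|\mathcal C|\le2Lmr$. We compare $\mathcal C$ with
$$H(r,\theta)=m\,\omega(r)+\eta(r)$$
in two regimes. In both, $\mu>0$ is an auxiliary parameter.

**Regime I.** Here $f=\lambda$, $g=\Lambda$, $0<\alpha<\sqrt{\lambda/\Lambda}$, and
$$\omega=r^{1+\alpha}+\mu r^{3/4},\qquad\eta=\varepsilon\omega.$$

**Regime II.** Here $f=g\in C^{0,2\gamma}(U')$, $\lambda\le f\le\Lambda$, $0<\gamma\le\frac14$, $r_0^\gamma\le\frac12$, and
$$\omega=r^2-r^{2+\gamma}+\mu r^{3/4},\qquad\eta=\varepsilon(r^{2+\gamma}+\mu r^{3/4}).$$

Regime II is needed only for Theorem 2. It gives a version of the known estimates for Hölder densities, in the form required there.

**Proposition 6.** *There are $\varepsilon>0$ and $M_0$ with the following property. They depend only on $n,k,\lambda,\Lambda,L,r_0,\sup_U\varphi$, and on $\alpha$ or on $\gamma,[f]_{2\gamma}$. In particular they do not depend on $\mu$.*

*Suppose that $M>0$ and*
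$$\mathcal C\le M\varphi(x)^{-4}H \tag{5}$$
*for all triples, with equality at some $(x,h,\theta)$. Suppose that $\sigma_k(D^2u)\ge f$ in $U'$ and $\sigma_k(D^2u)\le g$ near $x$. If $\varphi\equiv1$, suppose also that $[z,y]\subset U$. Then $M\le M_0$.*

*Proof.* We work at the triple of equality. There $0<\theta<1$, and by symmetry we may assume $\theta\le\frac12$. Put $\zeta=M\varphi^{-4}$.

**Step 0: constants.** In Regime I, fix $S_0$ with $\sqrt{\Lambda/\lambda}<S_0<1/\alpha$, and put $c_0=1-\alpha S_0$. In Regime II, put $S_0=1+\gamma r^\gamma/2\le2$ and $c_0=\gamma/2$.

Choose $\varepsilon<\frac14$ with
$$c_0/\varepsilon\ge1+18(1+\max\{S_0,2\}).$$
In Regime I require also
$$8S_0\sqrt\varepsilon\le c_0,\qquad(1-\sqrt\varepsilon)^kS_0^2\lambda>\Lambda. \tag{6}$$

Below, $c$ and $C$ depend only on the listed data. The symbol $o(1)$ denotes a quantity tending to $0$ as $M\to\infty$, at a rate depending only on those data. We derive a contradiction for large $M$.

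The definitions give
$$\omega\ge r^2/2,\qquad\omega/2\le r\omega'\le2\omega,\qquad r^2|\omega''|\le C\omega,$$
$$0\le r\eta'\le3\eta,\qquad r^2|\eta''|\le3\eta,\qquad\varepsilon r^{1/4}\le\delta:=\eta/\omega\le1.$$
The quantity $3p-p^2-\frac54$ is at least $\frac7{16}$ for $p\in[\frac34,\frac94]$, and it decreases for $p\ge2$. Applying this to each power $r^p$ in $H$ gives
$$P:=2rH_r-r^2H_{rr}-\tfrac54H\ge\tfrac7{16}H. \tag{7}$$

**Step 1: the chord is short.** From $\zeta m\omega\le\mathcal C\le2Lmr$ we get $r\le4L\varphi^4/M$. Hence $r<r_0$ and $r=o(\varphi(x))$. It follows that $[z,y]\subset U$ for either weight, and that $\zeta\le2\zeta(x)$ on this segment.

Put
$$q=D\log\zeta(x),\qquad a=4\zeta H/\varphi,\qquad N=\zeta\eta/r^2,$$
except that $a=0$ when $\varphi\equiv1$. For nonsmooth $u$, the meaning of $q$ is given in Step 3. Since $|q|\le C/\varphi$ and $\zeta H=\mathcal C\le Cr$,
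$$\delta^{-2}r|q|\le Cr^{1/2}/\varphi=o(1),\qquad a=o(r^{1/2}). \tag{8}$$
Also $N\ge cM$ in Regime I, and $N\ge cMr^\gamma$ in Regime II. So in both regimes
$$S_0^2-1=o(N). \tag{9}$$

**Step 2: a lower bound for $\theta$.** With $x'=(y+z)/2$ we have the identity
$$\mathcal C(x,h,\theta)=2\theta\,\mathcal C(x',h,\tfrac12)+\mathcal C(x,\tfrac h2,2\theta).$$
Apply (5) to both terms on the right and divide by $\zeta(x)$. This gives
$$\eta(r)\le4\theta\big(\tfrac14\omega(r)+\eta(r)\big)+2\theta\omega(r/2)+\eta(r/2)\le7\theta\omega(r)+2^{-3/4}\eta(r).$$
Consequently
$$\theta\ge c\delta,\qquad H\le Cm\omega,\qquad \frac{\omega}{2r}\le j:=\frac{H_r}{m}\le\frac{C\omega}r. \tag{10}$$

**Step 3: derivatives at the maximum.** The function $\Phi=\mathcal C-\zeta H$ has an interior maximum at $Z_0=(x,h,\theta)$. Suppose first that $u$ is twice differentiable at $x,y,z$. Let $p_i$ and $B_i\in K_{f(i)}$ be its gradient and Hessian at $i\in\{y,z\}$, and let $A=D^2u(x)$.

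The first and second order conditions in $h$ give
$$p_y-p_z=\zeta je,\qquad m\big((1-\theta)B_y+\theta B_z\big)\le C\zeta Hr^{-2}I.$$
Taking the trace and using (10), we find
$$|B_y|+|B_z|\le C\delta^{-2}N. \tag{11}$$

For $\xi\in\mathbb R^n$ and $\rho,\tau\in\mathbb R$, consider the path
$$s\mapsto(x+s\xi,\ (1+s\rho)h,\ \theta+s\tau/r).$$
At $s=0$,
$$\dot y=\xi+((1-\theta)r\rho-\tau)e,\qquad\dot z=\xi-(\theta r\rho+\tau)e,\qquad\ddot y=\ddot z=-2\rho\tau e.$$
Using $p_y-p_z=\zeta je$, we obtain
$$\ddot{\mathcal C}=\theta B_y[\dot y]+(1-\theta)B_z[\dot z]-A[\xi]+\frac{2\zeta j}r\,\tau\big(\xi_e-\tau+(1-2\theta)r\rho\big).$$
We also have $H_\theta=(1-2\theta)\omega$, $H_{\theta\theta}=-2\omega$, and
$$HD^2\zeta=\tfrac54\zeta H\,q\otimes q+a(A-D^2w).$$
Terms containing $w$ are omitted when $\varphi\equiv1$. With $\beta=q\cdot\xi$, the inequality $\ddot\Phi\le0$ reads
$$(1+a)A[\xi]\ge aD^2w[\xi]+\theta B_y[\dot y]+(1-\theta)B_z[\dot z]+\zeta Q, \tag{12}$$
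where
$$\begin{aligned}Q={}&\frac{2j}r\tau(\xi_e-\tau)+\frac{2\omega}{r^2}\tau^2+2(1-2\theta)\tau\Big(\frac{\eta'\rho}m-\frac{\omega\beta}r\Big)\\&-2rH_r\beta\rho-r^2H_{rr}\rho^2-\tfrac54H\beta^2.\end{aligned}$$

*The nonsmooth case.* In $\Phi$, replace $u(y),u(z)$ by the sup-convolution $u^s$. Replace $u(x)$, including its occurrence in $\varphi$, by the inf-convolution $u_s$. Then subtract $|Z-Z_0|^4$. The resulting function is semiconvex near $Z_0$, because $-(w-u_s)^{-4}$ is a smooth increasing function of a Lipschitz semiconvex function.

The maps $Z\mapsto x,y,z$ are submersions, so they pull null sets back to null sets. The theorems of Alexandrov and Jensen [CIL, Appendix] therefore give points $Z_s\to Z_0$ at which all three convolutions are twice differentiable and the first and second order conditions hold with errors tending to $0$ as $s\to0$.

The gradients are bounded by $L$, and the argument for (11) bounds the Hessians at the endpoints. Along a subsequence we obtain limits $p_i$, $q$ and $B_i\in K_{f(i)}$ satisfying (8) and (11). Inequality (12) holds with left side $(1+a_s)A_s[\xi]$ and an error tending to $0$. Here $a_s\to a$, and $A_s\notin\operatorname{int}K_{g_s}$ with $g_s\to g(x)$.

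We use $A$ only to derive (14) below. The same derivation applies to $A_s$ on letting $s\to0$.

**Step 4: completing the square.** Let $S\in[1,S_0]$, and define $\chi,t$ as follows.

- (A) In Regime I with $\theta\ge\sqrt\varepsilon$, put $\chi=0$ and $t=1+S$.
- (B) In all other cases, put $\chi=1/(1-\theta)$ and $t=(1-\theta)(1+S)$.

In both cases $t\ge1$. Setting $\rho=-\beta+\chi\tau/r$ gives
$$Q=\frac{2j}r\tau\xi_e-G\tau^2+2E\tau\beta+P\beta^2,$$
where
$$G=\frac{2j}r-\frac{2\omega}{r^2}-\frac{2(1-2\theta)\chi\eta'}{mr}+\chi^2H_{rr},$$
$$E=-(1-2\theta)\Big(\frac{\eta'}m+\frac\omega r\Big)+\chi(rH_{rr}-H_r).$$
By (10), $|E|\le Cj$. Now set
$$\ell=\xi_e+(E/j)\,r\beta,\qquad\tau=t\ell.$$
Then
$$Q=t\,\Delta\,r^{-2}\ell^2+P\beta^2,\qquad\text{where }\Delta=2rj-r^2Gt.$$

We claim that $\Delta\ge\eta$. Put
$$a_1=(1+S)\omega-Sr\omega',\qquad a_2=2r\omega'-(1+S)r^2\omega''.$$
A term $r^p$ in $\omega$ contributes $(1-S(p-1))r^p$ to $a_1$ and $p(2-(1+S)(p-1))r^p$ to $a_2$. In Regime I this gives $a_1,a_2\ge c_0\omega$. In Regime II, using $0\le S-1\le\gamma r^\gamma/2$, it gives
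$$a_1\ge\big(-\tfrac\gamma2+\gamma\big)r^{2+\gamma}+\mu r^{3/4},\qquad a_2\ge(-\gamma+4\gamma)r^{2+\gamma}+\mu r^{3/4}.$$
So $a_1,a_2\ge c_0\eta/\varepsilon$ in both regimes.

In case (A) we have $m\ge\sqrt\varepsilon/2$, and hence
$$\Delta=2a_1-2Sr\eta'/m\ge2(c_0-4S_0\sqrt\varepsilon)\omega\ge\eta.$$
In case (B),
$$\begin{aligned}\Delta&=2(1-\theta)a_1+\theta a_2+\frac{2r\eta'}m-\frac{1+S}{1-\theta}(2r\eta'+r^2\eta'')\\&\ge\Big(\frac{c_0}\varepsilon-18(1+S)\Big)\eta\ge\eta.\end{aligned}$$
This proves the claim. Combining it with (7) and $\xi_e^2\le2\ell^2+Cr^2\beta^2$, we obtain
$$\zeta Q\ge cN(\xi_e^2+r^2\beta^2). \tag{13}$$

**Step 5: removing the shear.** With these choices the velocities have the form
$$\dot y=R_{S_y}T_y\xi,\qquad\dot z=R_{S_z}T_z\xi,\qquad T_i=I+b_ir\,e\otimes q,\quad|b_i|\le C.$$
In case (A), $S_y=S_z=S$. In case (B), $S_z=S$ and $S_y=-1$, so that $R_{S_y}=I$. Call an endpoint $i$ *stretched* if $S_i=S$.

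For a small constant $c_1>0$, independent of $S$, put
$$X_i=R_{S_i}B_iR_{S_i}+c_1N\,e\otimes e.$$
By (11), $|X_i|\le C\delta^{-2}N$.

Suppose that $X_y,X_z\in\Gamma_k$. By (8), Lemma 4 applies. It gives $Y_i\in K_{\sigma_k(X_i)}$ with
$$\begin{aligned}B_i[R_{S_i}T_i\xi]&=X_i[T_i\xi]-c_1N(\xi_e+b_ir\beta)^2\\&\ge Y_i[\xi]-CN\big(c_1+\delta^{-2}r|q|\big)(\xi_e^2+r^2\beta^2).\end{aligned}$$
For $c_1$ small and $M$ large, (8) and (13) absorb the last term. Then (12) gives
$$(1+a)A\ge aD^2w+\theta Y_y+(1-\theta)Y_z.$$
In particular $A\in\Gamma_k$, so $\sigma_k(A)\le g(x)$. By concavity, **for every $S\in[1,S_0]$ with $X_y,X_z\in\Gamma_k$,**
$$(1+a)\,g(x)^{1/k}\ge\theta\,\sigma_k(X_y)^{1/k}+(1-\theta)\,\sigma_k(X_z)^{1/k}. \tag{14}$$

**Step 6: the dichotomy.** Put $\Theta_i=\sigma_{k-1}(B_i|e)>0$. A reflection will show that $\Theta_i$ must be small, and a stretch will show that it cannot be.

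First take $S=1$. By (4), both $X_i$ lie in $\Gamma_k$, and $\sigma_k(X_i)\ge f(i)+c_1N\Theta_i$.

In Regime I we have $\theta\ge c\varepsilon$, so (14) gives $N\Theta_i\le C$ at both endpoints. In Regime II, (14), (8) and the Hölder continuity of $f$ give
$$(f(z)+c_1N\Theta_z)^{1/k}-f(z)^{1/k}\le C(a+r^{2\gamma})=o(r^\gamma),$$
so $N\Theta_z=o(r^\gamma)$. By the lower bounds for $N$ in Step 1, $\Theta_i=o(1)$ at every stretched endpoint, in both regimes.

Now take $S=S_0$. At a stretched endpoint, (9) and Maclaurin's inequality give
$$(S_0^2-1)\sigma_k(B_i|e)\le o(N)\,\Theta_i^{k/(k-1)}\le c_1N\Theta_i.$$
Hence $X_i\in K_{S_0^2f(i)}$, by (4) and (3). If $y$ is not stretched, then $X_y\in K_{f(y)}$. So (14) applies again.

In Regime I, the stretched endpoints carry total weight at least $1-\sqrt\varepsilon$. Therefore
$$(1+o(1))\Lambda^{1/k}\ge(1-\sqrt\varepsilon)(S_0^2\lambda)^{1/k},$$
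contradicting (6). In Regime II we obtain
$$cr^\gamma\le\tfrac12(S_0^{2/k}-1)\lambda^{1/k}\le C(a+r^{2\gamma})=o(r^\gamma),$$
which is also a contradiction. $\square$

The proposition bounds second differences only from above. For $k$-convex functions this is enough.

**Lemma 7.** *Let $1<p\le2$. Suppose that $u$ is bounded and $k$-convex, and that*
$$u(x+h)+u(x-h)-2u(x)\le C_0|h|^p$$
*for $x$ in an open set $V$ and $|h|\le r_1$. Then $u\in C^{1,p-1}_{\rm loc}(V)$, with bounds depending only on $n,p,C_0,r_1,\sup|u|$ and the distance to $\partial V$.*

*Proof.* The function $u$ is subharmonic, and its mean over $\partial B_{2s}(x)$ exceeds $u(x)$ by at most $Cs^p$. Jensen's formula for subharmonic functions then bounds the mass of its Laplacian on $B_s(x)$ by $Cs^{n-2+p}$.

Let $v_s$ be the radial mollification of $u$ at scale $s$. It is $k$-convex, so
$$0\le v_s-u\le Cs^p,\qquad|D^2v_s|\le\operatorname{tr}D^2v_s\le Cs^{p-2}.$$
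If $p=2$, let $s\to0$. If $p<2$, these bounds show that $u$ is within $Cs^p$ of an affine function on each small ball $B_s(x)$. This is Campanato's criterion for $C^{1,p-1}$. $\square$

## 5. Interior estimates

**Proof of Theorem 1.** Put $4d=\operatorname{dist}(\{w-u\ge t\},\partial\Omega)>0$ and $\Omega_d=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)>d\}$. Mollify $w-2t$ to obtain a smooth $k$-convex function $\tilde w$ on $\Omega_d$ with $|\tilde w-w+2t|\le t$. Set
$$\varphi=\tilde w-u,\qquad U=\{x\in\Omega_d:\varphi>0\},\qquad r_0=\min\{d,1\}.$$
Then $U\subset\{w-u>t\}$, $\varphi=0$ on $\partial U$, and $\varphi\ge t$ on $\{w-u\ge4t\}$. By Lemma 5, $Du$ is bounded on $U'$ in terms of the stated data. So is $D\tilde w$.

Take $H$ from Regime I. Since $|\mathcal C|\le2Lr$ and $H\ge\varepsilon\mu r^{3/4}$, the quotient $\varphi^4\mathcal C/H$ extends continuously to
$$\overline U\times\overline B_{r_0}\times[0,1].$$
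It vanishes when $h=0$ or $x\in\partial U$. So its supremum $M$, if positive, is attained at a triple. Proposition 6 gives $M\le M_0$.

Letting $\mu\to0$ and taking $\theta=\frac12$, we obtain
$$u(x+h)+u(x-h)-2u(x)\le C\varphi(x)^{-4}|h|^{1+\alpha}\qquad(x\in U,\ |h|\le r_0/2).$$
Since $\varphi\ge t/2$ on a neighbourhood of $\{w-u\ge4t\}$ of controlled width, Lemma 7 finishes the proof. $\square$

**Proof of Theorem 2(a).** Since $u$ is Lipschitz, it satisfies (1) for some $\lambda,\Lambda$. By Theorem 1, the function $f=\psi(\cdot,u,Du)$ is locally Hölder continuous on $\{w>u\}$, and $\sigma_k(D^2u)=f$ there in the viscosity sense.

For any $s>0$, repeat the preceding proof on the domain $\{w-u>s\}$ with barrier $w-s$. Use Regime II, decreasing $r_0$ so that $r_0^\gamma\le\frac12$. This gives the second difference bound with $|h|^2$ in place of $|h|^{1+\alpha}$. Lemma 7 with $p=2$ concludes the proof. $\square$

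## 6. The global estimate

At the endpoints $y,z$, Proposition 6 uses only the subsolution property. We therefore extend $u$ across the boundary as a subsolution.

**Lemma 8.** *Let $\Omega$ be a bounded $C^3$ domain, and let $u\in C^2(\overline\Omega)$ satisfy (1). Then $u$ has a $C^{1,1}$ extension to the $d_0$-neighbourhood of $\Omega$ which, outside $\overline\Omega$, is $C^2$ and satisfies*
$$|D^2u|\le C,\qquad D^2u\in K_\Lambda.$$
*The constants $d_0,C$ depend only on $n,k,\lambda,\Lambda,\Omega$ and $\sup_{\partial\Omega}(|Du|+|D^2u|)$.*

*Proof.* Near $\partial\Omega$, let $d$ be the signed distance, positive outside. Put $\nu=Dd$, and let $\pi(x)=x-d\nu$ be the nearest point projection.

The function $b=(Du\cdot\nu)\circ\pi$ has controlled Lipschitz norm. Its mollification $G(x,s)$ at scale $s$ satisfies
$$|G-b|\le Cs,\qquad|D_{x,s}G|\le C,\qquad|D^2_{x,s}G|\le C/s.$$
For large constants $R,R'$ and small $d>0$, define
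$$V=u\circ\pi+d\,G(x,Rd)+R'd^2.$$
Then $V=u$ and $DV=Du$ on $\partial\Omega$. On $\nu^\perp$,
$$D^2(u\circ\pi)=D^2u(\pi x)-bD^2d+O(d),$$
$$D^2\big(d\,G(x,Rd)\big)=bD^2d+O(R^{-1}+Rd).$$
Hence
$$D^2V|\nu=D^2u(\pi x)|\nu+O(R^{-1}+Rd+R'd).$$
The mixed entries of $D^2V$ are $O(R)$, and $D^2V[\nu]=2R'+O(R)$.

The boundary Hessians of $u$ lie in a controlled compact subset of $\Gamma_k$. So their tangential blocks lie in a controlled compact subset of $\Gamma_{k-1}$. Fix $R$ so large that $D^2V|\nu$ stays in such a compact subset whenever $(R+R')d\le1/R$. In that collar,
$$\sigma_k(D^2V)\ge cR'-C(R).$$
Choose $R'$ so that the right side is at least $\Lambda$, and then choose $d_0$. By (3), $D^2V\in K_\Lambda$. $\square$

**Proof of Theorem 2(b).** The function $f_0=\psi(\cdot,u,Du)$ lies between controlled constants $\lambda,\Lambda>0$. Extend $u$ by Lemma 8.

Let $f$ be any continuous function with values in $[\lambda,\Lambda]$ such that $f\le f_0$ on $\Omega$. The extension satisfies $D^2u\in K_f$ almost everywhere. By mollification and the convexity of the sets $K_t$, it satisfies $\sigma_k(D^2u)\ge f$ in the viscosity sense.

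Take $r_0\le d_0/5$ small, let $U$ be the $2r_0$-neighbourhood of $\Omega$, and let $\varphi\equiv1$. Use Regime I with $\alpha=\frac12\sqrt{\lambda/\Lambda}$. As before, the supremum $M$ of $\mathcal C/H$ over $x\in\overline U$ is attained. Suppose $M>0$. There are three cases.

1. *The segment $[z,y]$ misses $\overline\Omega$.* Then $\mathcal C\le Cmr^2$, so $M\le C$.

2. *The segment meets $\overline\Omega$ and $x\notin\Omega$.* The segment lies in $U$. Varying $\theta$ with $y,z$ fixed shows that $u|_{[z,y]}$ is touched from below at $x$ by a parabola with second derivative $2M\omega/r^2\ge M$. On the other hand, $|D^2u|\le C$ almost everywhere in some ball around $x$. For $x\in\partial\Omega$ this follows from the boundary bound and the continuity of $D^2u$ on $\overline\Omega$. Hence $M\le C$.

3. *The point $x$ lies in $\Omega$.* Then $[z,y]\subset U$, and Proposition 6 gives $M\le M_0$.

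Letting $\mu\to0$ and applying Lemma 7, we obtain a bound for $\|u\|_{C^{1,\alpha}(\overline\Omega)}$.

It follows that $f_0$ has controlled $C^{0,2\gamma}(\overline\Omega)$ norm for some $\gamma\in(0,\frac14]$. Extend $f_0$ to a function $f$ on $\mathbb R^n$ with the same bounds and Hölder seminorm. Repeat the three cases in Regime II. Lemma 7 with $p=2$ gives $\sup_\Omega|D^2u|\le C$. $\square$
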